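\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\VC}{VC}
\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Tight Hardness for Approximating the VC and Littlestone Dimensions}
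\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to lower order terms, the time needed to approximate the VC dimension and the Littlestone dimension of a concept class given as a matrix of size $n$. Brute force achieves ratio $\log^{\alpha}n$ in time $n^{O(\log^{1-\alpha}n)}$. We prove that for every $0\le\alpha<1$, ratio $O(\log^\alpha n)$ requires time $n^{\log^{1-\alpha-o(1)}n}$, unless {\sc 3SAT} with $s$ clauses has a randomized $2^{s^{1-\Omega(1)}}$-time algorithm. In particular, every constant factor requires time $n^{\log^{1-o(1)}n}$. This answers a question of Manurangsi and Rubinstein \cite{MR17}, up to the $o(1)$ term. For large constant factors, the best previous bound from a worst-case assumption was about $n^{\log^{1/3}n}$ \cite{Man23}.

The reduction applies birthday repetition to a new almost-linear PCP in which a prover gains nothing by answering a few questions many times. This PCP is built from a tensor power of a linear lossless expander, and is analyzed by an entropy argument.
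\end{abstract}

\section{Introduction}

The {\sc VC dimension} \cite{VC71} and the {\sc Littlestone dimension} \cite{Lit88} are the two basic measures of how hard a concept class is to learn. The first determines the sample complexity of PAC learning \cite{BEHW89}, and the second equals the optimal number of mistakes in online learning. Since the work of Linial, Mansour and Rivest \cite{LMR91}, a line of research has asked how quickly they can be computed when the class is given explicitly, as a $0/1$ matrix with $n$ entries.

Both dimensions are at most $\log n$, so both can be computed in time $n^{O(\log n)}$. Exact computation is {\bf LOGNP}-hard \cite{PY96,FL98}. In most uses, however, only the order of magnitude matters:

\begin{problem}[Constant factor approximation \cite{MR17}, Informal]\label{prob:const}
Can either dimension be approximated to within some constant factor substantially faster than $n^{O(\log n)}$?
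\end{problem}

\noindent One can also trade accuracy for time. Stopping the exhaustive search at depth $(\log n)/\rho$ gives a $\rho$-approximation in time $n^{O(1+(\log n)/\rho)}$ (see Appendix~\ref{app:alg}).

\begin{problem}[Time versus approximation, Informal]\label{prob:tradeoff}
Is there any ratio $\rho$ for which truncated exhaustive search can be substantially improved?
\end{problem}

Earlier lower bounds from worst-case assumptions are tight only at the two ends of this tradeoff. Manurangsi and Rubinstein \cite{MR17} proved that time $n^{\log^{1-o(1)}n}$ is needed for ratios below $2$ in the case of the VC dimension, and for ratios very close to $1$ in the case of the Littlestone dimension. They left larger constants open. Manurangsi \cite{Man23} ruled out nearly logarithmic ratios in polynomial time, building on the biclique reductions of \cite{Man17,CCK20}. For arbitrary constant ratios his lower bound is about $n^{\log^{1/3}n}$. More generally, the parameters of his reduction exclude ratio $\log^\alpha n$ in time $n^{\log^\beta n}$ when $\alpha+3\beta<1$. He also obtained an $n^{\Omega(\log n)}$ bound for constant ratios, but from an average-case assumption, the Strongish Planted Clique Hypothesis \cite{MRS21}.

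In this work we give a negative answer to both problems under a worst-case assumption. The worst-case results above were stated under forms of the Exponential Time Hypothesis, which has recently been refuted by slightly subexponential algorithms (see \cite{MBD26}). We use the randomized form of the weaker \emph{Satisfiability Hypothesis} (SH) \cite{SH90,MBD26}, which says that {\sc 3SAT} with $s$ clauses requires time $2^{s^{1-o(1)}}$.

\begin{theorem}[Main Result]\label{thm:main}
Let $\alpha,\beta\ge0$ be constants with $\alpha+\beta<1$, and assume randomized SH. No randomized algorithm running in time $n^{O(\log^\beta n)}$ can, given a concept class $\cC$ of size $n$ and an integer $t$, distinguish between:
\begin{description}
\item[Completeness] $\VC(\cC)\ge t$; and
\item[Soundness] $\Ldim(\cC)<t/\log^\alpha n$.
\end{description}
\end{theorem}

Since $\VC(\cC)\le\Ldim(\cC)$, the theorem applies to both dimensions at once. Constant factors in the ratio are absorbed by slightly increasing $\alpha$. Together with exhaustive search, this gives a complete classification.

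\begin{corollary}\label{cor:main}
Assume randomized SH, and let $\alpha,\beta\ge0$. The VC dimension has an $O(\log^\alpha n)$-approximation running in time $n^{O(\log^\beta n)}$ if and only if $\alpha+\beta\ge1$. The same holds for the Littlestone dimension.
\end{corollary}

The lower bound extends to every parameter that lies between $\Omega(\VC)$ and $O(\Ldim)$. Examples are the sample complexity of PAC learning with small constant error and failure probability, and the optimal mistake bound of a randomized online learner.

\subsubsection*{Techniques}

We work in the birthday repetition framework of Aaronson, Impagliazzo and Moshkovitz \cite{AIM14}. An element of our domain consists of answers to about $t$ questions of a PCP of length about $s$. The domain has size about $2^t$, and about $s/t$ elements suffice to see the entire proof. Each element has a \emph{footprint}, the set of (position, value) pairs that it asserts. Elements that come from one correct proof have footprints whose union has one value per position. We arrange that if the formula is unsatisfiable, then \emph{every} collection of about $s/t$ elements has a noticeably larger union.

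A concept tests the size of the union. It picks a random set of pairs, and may accept only elements whose footprints lie inside that set. As in \cite{Man23}, accepting each such element with probability $1/2$ turns the gap into a gap between $\VC\ge t$ and $\Ldim\lesssim s/t$. Constant ratios correspond to $t\approx\sqrt s$, and larger values of $t$ give the rest of the tradeoff.

The difficulty is that a cheating prover can put many values on a few positions and none on the others. This does not enlarge the union. It may well increase the number of available answers, since a question with $j$ positions and two values at each can have $2^j$ answers. The same obstacle appears for {\sc Densest $k$-Subgraph}, where Braverman, Ko, Rubinstein and Weinstein \cite{BKRW17} first control the multiple labels by a chain rule over prefixes, and only then apply the soundness of the PCP. Our analysis has these two steps as well. Khot's quasi-random PCP \cite{Kho06} also overcomes the obstacle, but its proof is far too long for a tight time bound.

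We remove the obstacle with a code. We place the proof on a grid and attach a tag of $s^{o(1)}$ bits to each point. A question is an axis-parallel line. The tags come from a tensor power of the linear lossless expander of Guruswami, Umans and Vadhan \cite{GUV09}. As a result, any $b$ distinct answers on a line show nearly $b$ distinct tags at a typical point of the line, even when $b$ is as large as the whole grid. A prover with a nearly optimal union must therefore use about the same number of values at all points of a line, and hence at all points of the grid. That number can only be one, and ordinary PCP soundness applies.

\subsection{Open problems}

We mention two questions that our reduction leaves open.

\paragraph{Removing the randomness}
Like the reductions of \cite{MR17,Man23}, ours is randomized. The PCP is explicit, but the domain and the concepts are sampled.

\begin{problem}[Deterministic reduction]
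Prove Theorem~\ref{thm:main} for deterministic algorithms, assuming only deterministic SH.
\end{problem}

\paragraph{Lower order terms}
We do not rule out time $n^{o(\log n)}$, for two reasons. SH is insensitive to $s^{o(1)}$ factors in the exponent, and our reduction loses a factor of $2^{O(\sqrt{\log s\log\log s})}$ there.

\begin{problem}[Polylogarithmic overhead]
Prove Theorem~\ref{thm:reduction} with $\polylog s$ in place of $2^{O(\sqrt{\log s\log\log s})}$.
\end{problem}

\section{Preliminaries}

All logarithms are base $2$. A \emph{concept class} $\cC$ is a nonempty family of subsets of a finite domain $X$. It is given by its incidence matrix, and its size is $n=\max\{2,|X|\cdot|\cC|\}$. A $\rho$-approximation of a quantity $Q$ is a number in $[Q/\rho,Q]$.

\begin{definition}[VC and Littlestone dimensions]
A set $S\subseteq X$ is \emph{shattered} if every subset of $S$ has the form $c\cap S$ with $c\in\cC$. The largest size of a shattered set is $\VC(\cC)$.

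A \emph{mistake tree} is a complete binary tree whose internal nodes carry elements of $X$, with the following property. For every root-to-leaf path, some concept contains all the elements at which the path turns right, and none of those at which it turns left. The largest depth of a mistake tree is $\Ldim(\cC)$.
\end{definition}

We have $\VC(\cC)\le\Ldim(\cC)\le\log|\cC|$. The next bound is essentially from \cite{Man23}.

\begin{fact}\label{fact:ldim}
If every set of $K$ elements is contained in fewer than $K'$ concepts, then $\Ldim(\cC)<K+\log K'$.
\end{fact}
\begin{proof}
Take a mistake tree of depth $j\ge K$, and turn right $K$ times from the root. The $K$ elements on the way are distinct, since an element cannot repeat along a path of a mistake tree. The $2^{j-K}$ leaves below give distinct concepts that contain all of them. Hence $2^{j-K}<K'$.
\end{proof}

\begin{fact}\label{fact:tail}
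A sum of independent $0/1$ random variables with expectation at most $\mu$ is at least $K$ with probability at most $\mu^K$, for every integer $K\ge1$.
\end{fact}
\noindent This is a union bound over the sets of $K$ variables.

\subsection{Information theory}

We write $H(F)$ for the Shannon entropy of a random variable $F$. We need only two facts.

\begin{fact}[Chain Rule]\label{fact:chain}
$H(F_1,\dots,F_w)=\sum_{i=1}^wH(F_i\mid F_{<i})$.
\end{fact}

\begin{fact}\label{fact:max}
If the most likely value of $F$ has probability $\mu^*$, then $H(F)\ge\log(1/\mu^*)\ge1-\mu^*$.
\end{fact}

\subsection{Lossless expanders}\label{sec:guv}

Let $q$ be a power of two, and let $D\ge2$ and $h\ge1$ be integers with $Dh<q$. Let $\cP$ be the set of polynomials over $\F_q$ of degree less than $D$, and fix an irreducible polynomial $E$ of degree $D$. For $f\in\cP$ and $y\in\F_q$ define
\[
G_y(f):=\big(f_0(y),\dots,f_{h-1}(y)\big)\in\F_q^h,\qquad\text{where } f_i:=f^{2^i}\bmod E .
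\]
Squaring is additive in characteristic two, so each map $G_y$ is $\F_2$-linear, as observed by Cheraghchi \cite{Che10}.

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
Let $\theta:=Dh/q$. Every $\cL\subseteq\cP$ with $|\cL|\le2^h$ satisfies
\[
\E_{y\in\F_q}\,|G_y(\cL)|\ge(1-\theta)\,|\cL| .
\]
\end{theorem}
\noindent The short proof is recalled in Appendix~\ref{app:guv}.

\subsection{{\sc 3SAT} and the PCP Theorem}

\begin{hypothesis}[Randomized SH]
For every $\delta>0$, no randomized algorithm decides {\sc 3SAT} on formulas with $s$ clauses in time $2^{O(s^{1-\delta})}$ with error probability at most $1/3$.
\end{hypothesis}

We use Dinur's PCP, combined with the standard linear-size reduction to bounded occurrence \cite{PY91}. See \cite{AIM14} for this formulation.

\begin{theorem}[PCP Theorem \cite{Din07}]\label{thm:pcp}
There are a rational $\eta\in(0,1)$, an integer $d$, and a polynomial time reduction that maps a 3CNF formula $\varphi$ with $s$ clauses to a 3CNF formula $\psi_0$ with $M_0\le s\cdot\polylog s$ clauses, such that:
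\begin{itemize}
\item (Completeness) If $\varphi$ is satisfiable, so is $\psi_0$.
\item (Soundness) Otherwise, every assignment violates at least $\eta M_0$ clauses of $\psi_0$.
\item (Bounded occurrence) Each clause has three distinct variables, and each variable occurs in at least one and at most $d$ clauses.
\end{itemize}
\end{theorem}
\noindent Taking copies of $\psi_0$ on disjoint sets of variables preserves the three properties. In particular we may assume $M_0\ge s$.

\section{Main Proof}

Throughout, $s$ is sufficiently large and $\lambda:=\sqrt{\log s\log\log s}$, so that $2^{O(\lambda)}=s^{o(1)}$. We prove the following unconditional statement.

\begin{theorem}[Reduction]\label{thm:reduction}
There is a randomized algorithm that, given a 3CNF formula $\varphi$ with $s$ clauses and an integer $10\le t\le s$, runs in time $2^{t\cdot2^{O(\lambda)}}$ and outputs a concept class $\cC$ for which the following holds with probability at least $0.9$.
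\begin{itemize}
\item (Completeness) If $\varphi$ is satisfiable, then $\VC(\cC)\ge t$.
\item (Soundness) If $\varphi$ is unsatisfiable, then $\Ldim(\cC)\le(s/t)\cdot2^{O(\lambda)}$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:reduction}]
Since $1+\beta<2-\alpha$, there is a rational $\tau$ with
\[
\frac1{2-\alpha}<\tau<\frac1{1+\beta}.
\]
Run the reduction with $t=\lceil s^\tau\rceil$. The output has $\log n\le s^{\tau+o(1)}$. In the soundness case
\[
\Ldim(\cC)\cdot\log^\alpha n\le s^{1-\tau+\alpha\tau+o(1)}<t,
\]
because $(2-\alpha)\tau>1$. A distinguishing algorithm, with its error reduced to $0.1$ by repetition, therefore decides $\varphi$ with error at most $0.2$. The total time is $2^{s^{(1+\beta)\tau+o(1)}}$. As $(1+\beta)\tau<1$, this contradicts randomized SH.
\end{proof}

\subsection{Construction}

\paragraph{The grid}
Let $\psi_0$ be the formula of Theorem~\ref{thm:pcp}, and set
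\[
m:=\Big\lceil\sqrt{\log s/\log\log s}\,\Big\rceil,\qquad
R:=\Big\lceil\frac{128\,dm}{\eta}\Big\rceil,\qquad
\eps:=\frac{\eta}{32\,dR}.
\]
Let $q$ be the least power of two with $q^m\ge RM_0$. A \emph{point} is an element of $\F_q^m$, and there are $P:=q^m$ points. A \emph{line} in direction $j\in[m]$ is a set of $q$ points that agree outside coordinate $j$. There are $T:=mq^{m-1}$ lines.

Let $\psi$ consist of $\lfloor P/(RM_0)\rfloor$ disjoint copies of $\psi_0$. It has $M$ clauses and $\nu$ variables, where
\begin{equation}\label{eq:M}
\frac P{2R}\le M\le\frac PR,\qquad \nu\le3M\le\frac{3P}R .
\end{equation}
Give each point $v$ a clause $C(v)$ of $\psi$, in such a way that every clause is given to at least $R$ points. Put $u:=P+\nu$, and note that $u\le2P$.

\paragraph{Tags}
Let $h:=\log(4P)$, let $g$ be the least power of two with $g\ge2h^2/\eps$, and let $D:=q/g$. Since $g\le\polylog s$ and $q=2^{\Theta(\lambda)}$, the number $D$ is an integer and $D\ge2$. We use the maps $G_y$ of Section~\ref{sec:guv} with these parameters. Here $\theta=h/g$, so
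\begin{equation}\label{eq:theta}
2\theta h\le\eps .
\end{equation}
Partition $\F_q$ into sets $I_1,\dots,I_g$ of size $D$. For a vector $z\colon\F_q\to\F_2$, let $f^{z,i}\in\cP$ be the polynomial that agrees with $z$ on $I_i$. For $y\in\F_q$ define
\[
\Gamma_y(z):=\big(z(y),\,G_y(f^{z,1}),\dots,G_y(f^{z,g})\big)\in\F_2^{r},\qquad r:=1+gh\log q,
\]
where field elements are written in a fixed $\F_2$-basis. The map $\Gamma_y$ is $\F_2$-linear, and its first output bit is $z(y)$.

We apply these maps to arrays of bits. Suppose that axis $j$ of an array is indexed by $\F_q$. \emph{Applying $\Gamma_y$ along axis $j$} replaces each one-dimensional slice in direction $j$ by its image under $\Gamma_y$, after which axis $j$ is indexed by $[r]$. This is the tensor product of $\Gamma_y$ with identity maps, so applications along different axes commute.

\paragraph{Answers and footprints}
\begin{itemize}
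\item A \emph{symbol} is a bit array $\sigma$ indexed by $[r]^m\times[3]$. Its \emph{payload} is $\sigma(1,\dots,1,\cdot)\in\F_2^3$.
\item A \emph{label} for a line $\ell$ in direction $j$ is a bit array $z$ indexed by $[r]^{j-1}\times\F_q\times[r]^{m-j}\times[3]$. For $v\in\ell$, let $z[v]$ be the symbol obtained from $z$ by applying $\Gamma_{v_j}$ along axis $j$.
\item An \emph{answer} is a pair $(\ell,z)$ such that for every $v\in\ell$, the payload of $z[v]$, read as an assignment to the three variables of $C(v)$, satisfies $C(v)$. Let $\cA$ be the set of answers.
\item The universe $U$ consists of all \emph{point pairs} (point, symbol) and all \emph{variable pairs} (variable of $\psi$, bit).
\item The \emph{footprint} of an answer $(\ell,z)$ is the subset of $U$ formed by taking, for every $v\in\ell$, the point pair $(v,z[v])$ and the three variable pairs that the payload of $z[v]$ assigns to $C(v)$.
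\end{itemize}
A set $W\subseteq U$ \emph{supports} an answer if it contains the footprint of that answer.

A symbol has $3r^m$ bits and a label has $3qr^{m-1}$ bits. Both numbers are $2^{O(\lambda)}$, and $P\le s\cdot2^{O(\lambda)}$ (see Appendix~\ref{app:par}). We may therefore fix an integer $\Lambda=2^{O(\lambda)}$ with
\begin{equation}\label{eq:Lambda}
|U|+1\le2^\Lambda,\qquad|\cA|\le2^\Lambda,\qquad u\le s\Lambda,\qquad1/\eps\le\Lambda .
\end{equation}
Everything so far, including the polynomial $E$, can be computed by enumeration in time $2^{2^{O(\lambda)}}$.

\paragraph{The concept class}
Let $k:=\lceil3t/\eps\rceil$ and $\zeta:=(1-1/u)^k$. Then
\begin{equation}\label{eq:zeta}
k\le4t\Lambda,\qquad4^{-k}\le\zeta^u\le\e^{-k}.
\end{equation}
The domain is a sparse random sample of tuples, as in randomized graph products \cite{BS92}.
\begin{itemize}
\item Put each $k$-tuple of answers into $X$ independently with probability $p:=4t/T^k$. The footprint $U_x$ of a tuple $x$ is the union of the footprints of its entries.
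\item Sample $N:=\lceil4^t\zeta^{-u}\rceil$ concepts independently. To sample one, first choose $Z\subseteq U$ by including each member of $U$ independently with probability $\zeta$. Then put each $x\in X$ with $U_x\subseteq Z$ into the concept independently with probability $1/2$, and leave out all other elements.
\end{itemize}
Let $\cC$ be the set of sampled concepts. We have $|X|\le|\cA|^k\le2^{\Lambda k}$ and $N\le2\cdot4^{t+k}$, so the running time is $2^{t\cdot2^{O(\lambda)}}$. All probabilities are rational. Within the same time bound they can be simulated by fair coins, with total statistical error at most $0.01$.

\paragraph{Completeness}
Fix a satisfying assignment of $\psi$. Let $\omega$ be the array indexed by $\F_q^m\times[3]$ in which $\omega(v,\cdot)$ lists the values of the variables of $C(v)$. For a point $v$, let $\sigma_v$ be the symbol obtained from $\omega$ by applying $\Gamma_{v_i}$ along axis $i$ for every $i\in[m]$. Its payload is $\omega(v,\cdot)$. Let $W^*$ consist of the $P$ pairs $(v,\sigma_v)$ and the $\nu$ variable pairs of the assignment, so that $|W^*|=u$.

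Consider a line $\ell$ in direction $j$. For $i\ne j$ the coordinate $v_i$ is constant on $\ell$. Applying $\Gamma_{v_i}$ to $\omega$ along each of these axes gives a label $z$, and by commutativity $z[v]=\sigma_v$ for all $v\in\ell$. Thus $W^*$ supports an answer on each of the $T$ lines.

The number of $k$-tuples of these $T$ answers that enter $X$ is binomial with mean $4t$. By Chebyshev's inequality it is less than $t$ with probability at most $4/(9t)<0.05$. Otherwise, fix a set $S\subseteq X$ of $t$ such tuples. Each sampled concept has $W^*\subseteq Z$ with probability $\zeta^u$, and conditioned on this its intersection with $S$ is uniformly random. The probability that $S$ is not shattered is therefore at most
\[
2^t\big(1-\zeta^u2^{-t}\big)^N\le2^t\exp(-2^t)<0.01 .
\]
This proves the completeness part of Theorem~\ref{thm:reduction}.

\section{Soundness}

From now on $\varphi$ is unsatisfiable, so every assignment violates at least $\eta M$ clauses of $\psi$. The following theorem gives the soundness part of Theorem~\ref{thm:reduction}.

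\begin{theorem}[Soundness]\label{thm:soundness}
With probability at least $0.99$, we have $\Ldim(\cC)\le40\Lambda^4\cdot s/t$.
\end{theorem}

The main step is to show that a set $W$ only slightly larger than $u$ supports noticeably fewer than $T$ answers (Lemma~\ref{lem:gap}).

\subsection{The entropy argument}

Theorem~\ref{thm:guv} concerns a single polynomial, whereas a label consists of a very large number of them. A union bound over these polynomials would be useless. Instead, we charge the loss at each polynomial to the entropy that it contributes.

\begin{claim}\label{cla:decode}
Let $F$ be a random variable in $\cP$ that takes at most $2^h$ values, and let $y\in\F_q$ be uniform and independent of $F$. There is a function $\Dec$ such that
\[
\Pr\big[\Dec(y,G_y(F))\ne F\big]\le2\theta\cdot H(F).
\]
\end{claim}
\begin{proof}
Let $\mu$ be the distribution of $F$ and let $\mu^*:=\max_f\mu(f)$. Let $\Dec(y,\xi)$ be a most likely $f$ among those with $G_y(f)=\xi$. For $0\le\gamma<\mu^*$ put $\cL_\gamma:=\{f:\mu(f)>\gamma\}$, a nonempty set of size at most $2^h$. The decoder succeeds with probability
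\[
\E_y\sum_{\xi\in G_y(\cP)}\ \max_{f:\,G_y(f)=\xi}\mu(f)=\int_0^{\mu^*}\E_y|G_y(\cL_\gamma)|\,d\gamma ,
\]
and we also have $\int_0^{\mu^*}|\cL_\gamma|\,d\gamma=1$.

The difference $|\cL_\gamma|-\E_y|G_y(\cL_\gamma)|$ is zero if $|\cL_\gamma|=1$. If $|\cL_\gamma|\ge2$, it is at most $\theta|\cL_\gamma|$ by Theorem~\ref{thm:guv}. In both cases it is at most $2\theta(|\cL_\gamma|-1)$. Hence the decoder fails with probability at most
\[
2\theta\int_0^{\mu^*}\big(|\cL_\gamma|-1\big)\,d\gamma=2\theta(1-\mu^*)\le2\theta\cdot H(F),
\]
where the last step is Fact~\ref{fact:max}.
\end{proof}

\begin{lemma}[Distinct labels have distinct symbols]\label{lem:lossless}
Let $\ell$ be a line and let $\cL$ be a set of at most $2^h$ labels for $\ell$. Then
\[
\E_{v\in\ell}\,\big|\{z[v]:z\in\cL\}\big|\ge(1-\eps)\,|\cL| .
\]
\end{lemma}
\begin{proof}
Assume that $\cL$ is nonempty, and let $j$ be the direction of $\ell$. A label has $3r^{m-1}$ slices in direction $j$, and each slice is determined by its $g$ interpolating polynomials. So a label $z$ is determined by a tuple $(F_1,\dots,F_w)\in\cP^w$, where $w=3gr^{m-1}$. The symbol $z[v]$ contains $G_y(F_1),\dots,G_y(F_w)$ for $y=v_j$.

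Choose $z\in\cL$ and $v\in\ell$ uniformly and independently. For each $i$ and each possible value of the prefix $F_{<i}$, apply Claim~\ref{cla:decode} to the conditional distribution of $F_i$, and call the resulting function $\Dec_{i,F_{<i}}$. Given $v$ and $z[v]$, we decode $F_1,\dots,F_w$ in order, each time using the function that belongs to the prefix decoded so far. If this procedure fails to recover $z$, then its first mistake is made after a correct prefix. So it fails with probability at most
\begin{align*}
\sum_{i=1}^w\Pr\big[\Dec_{i,F_{<i}}(y,G_y(F_i))\ne F_i\big]
&\le2\theta\sum_{i=1}^wH(F_i\mid F_{<i})&&\text{(Claim~\ref{cla:decode})}\\
&=2\theta\log|\cL|&&\text{(Fact~\ref{fact:chain})}\\
&\le2\theta h\le\eps .&&\text{(by \eqref{eq:theta})}
\end{align*}
For a fixed $v$, the procedure recovers at most one label for each value of $z[v]$. Its success probability is thus at most $\E_v|\{z[v]:z\in\cL\}|/|\cL|$, and the lemma follows.
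\end{proof}

\subsection{Repeated answers}

We now show that a small set which supports many answers must reach almost every point. Call a point $v$ \emph{empty} for $W$ if $W$ contains no point pair $(v,\sigma)$.

\begin{lemma}[Few empty points]\label{lem:spread}
Suppose that $|W|\le(1+\eps)u$ and that $W$ supports at least $(1-\eps)T$ answers. Then $W$ contains at least $(1-2\eps)P$ point pairs, and the fraction $\delta$ of empty points is at most $\eta/(16d)$.
\end{lemma}
\begin{proof}
Let $a(v)$ be the number of point pairs of $W$ at $v$, and let $b(\ell)$ be the number of answers on $\ell$ that $W$ supports. Choose a uniform line $\ell$ and a uniform point $v\in\ell$. Then $v$ is uniform in $\F_q^m$. Write $\bar a:=\E\,a(v)$ and $\bar b:=\E\,b(\ell)$. By assumption $\bar b\ge1-\eps$. By \eqref{eq:M} and $u\le2P$,
\begin{equation}\label{eq:abar}
\bar a\le\frac{|W|}P\le1+\frac3R+2\eps .
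\end{equation}

Every line has $b(\ell)<2^h$. Otherwise we could apply Lemma~\ref{lem:lossless} to $2^h=4P$ of its supported answers, and find at least $(1-\eps)q\cdot4P>|W|$ point pairs in $W$.

We may thus apply Lemma~\ref{lem:lossless} to all the supported answers on $\ell$. The number of symbols that they show at $v$ is at most $\min\{a(v),b(\ell)\}$. Averaging over $\ell$ gives
\[
\E\min\{a(v),b(\ell)\}\ge(1-\eps)\,\bar b .
\]
In particular $\bar a\ge(1-\eps)^2\ge1-2\eps$, which is the first assertion. Moreover, using \eqref{eq:abar},
\begin{equation}\label{eq:close}
\E\,|a(v)-b(\ell)|=\bar a+\bar b-2\,\E\min\{a(v),b(\ell)\}\le\bar a-(1-2\eps)\bar b\le\frac3R+5\eps\le\frac4R .
\end{equation}

Now let $v$ and $v'$ be independent uniform points, and move from $v$ to $v'$ by changing one coordinate at a time. The two ends of step $j$ are independent uniform points on a uniform line $\ell$ in direction $j$. Compare the value of $a$ at each end with $b(\ell)$, and sum over $j$. By the triangle inequality and \eqref{eq:close},
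\[
\E\,|a(v)-a(v')|\le2m\cdot\frac4R .
\]
On the other hand, we always have
\[
|a(v)-a(v')|\ge a(v')\cdot\mathbf 1[a(v)=0]+a(v)\cdot\mathbf 1[a(v')=0],
\]
so the same expectation is at least $2\delta\bar a\ge\delta$. Therefore $\delta\le8m/R\le\eta/(16d)$.
\end{proof}

\subsection{Clause violations}

A set with few empty points contains a satisfying assignment for nearly every clause. Since $\psi$ is far from satisfiable, it must give both values to many variables, and this makes it too large.

\begin{lemma}[Gap]\label{lem:gap}
Every $W\subseteq U$ with $|W|\le(1+\eps)u$ supports fewer than $(1-\eps)T$ answers.
\end{lemma}
\begin{proof}
Suppose that $W$ is a counterexample. After deleting members of $W$, we may assume that $W$ is the union of the footprints of the answers it supports. Let $\delta\le\eta/(16d)$ be as in Lemma~\ref{lem:spread}.

Call a clause \emph{seen} if it equals $C(v)$ for a nonempty point $v$. Such a point lies on the line of a supported answer, so $W$ contains three variable pairs that together satisfy the clause. Each clause was given to at least $R$ points. By \eqref{eq:M}, the number of unseen clauses is at most $\delta P/R\le2\delta M$.

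Let $\nu_0$ be the number of variables with no value in $W$, and let $\nu_2$ be the number with both values. A variable with no value occurs in an unseen clause, so $\nu_0\le6\delta M$. Consider an assignment that gives each variable its value in $W$ whenever that value exists and is unique. It satisfies every seen clause that has no variable with both values. Hence
\[
\eta M\le2\delta M+d\,\nu_2 .
\]
The number of variable pairs in $W$ is therefore
\[
\nu-\nu_0+\nu_2\ \ge\ \nu+\Big(\frac\eta d-8\delta\Big)M\ \ge\ \nu+\frac{\eta M}{2d}\ \ge\ \nu+\frac{\eta P}{4dR}\ =\ \nu+8\eps P .
\]
By Lemma~\ref{lem:spread}, $W$ also contains at least $(1-2\eps)P$ point pairs. Thus $|W|\ge u+6\eps P\ge(1+3\eps)u$, a contradiction.
\end{proof}

\subsection{From answers to concepts}

It remains to analyze the two sampling steps. Set
\[
K:=\lceil3u\Lambda/t\rceil,\qquad K':=5\Lambda^2K .
\]
Call $X$ \emph{good} if every set $S\subseteq X$ of size $K$ satisfies $\big|\bigcup_{x\in S}U_x\big|>(1+\eps)u$.

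\begin{claim}\label{cla:domain}
$X$ is good with probability at least $1-2^{-u\Lambda}$.
\end{claim}
\begin{proof}
Fix $W\subseteq U$ with $|W|\le(1+\eps)u$. A tuple $x$ has $U_x\subseteq W$ exactly when $W$ supports all of its entries. By Lemma~\ref{lem:gap}, the expected number of such tuples in $X$ is at most
\[
\big((1-\eps)T\big)^k\cdot p\le4t\,\e^{-\eps k}\le4t\,\e^{-3t}\le2^{-t}.
\]
By Fact~\ref{fact:tail}, there are $K$ or more of them with probability at most $2^{-tK}\le2^{-3u\Lambda}$. The number of choices for $W$ is at most $(|U|+1)^{2u}\le2^{2u\Lambda}$, and a union bound completes the proof.
\end{proof}

\begin{claim}\label{cla:concepts}
Fix a good $X$. With probability at least $1-2^{-t}$, every set of $K$ elements of $X$ is contained in fewer than $K'$ concepts.
\end{claim}
\begin{proof}
Fix $S\subseteq X$ of size $K$. A sampled concept can contain $S$ only if $Z\supseteq\bigcup_{x\in S}U_x$, which has probability at most $\zeta^{(1+\eps)u}$. By \eqref{eq:zeta}, the expected number of samples that contain $S$ is at most
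\[
N\zeta^{(1+\eps)u}\le2\cdot4^t\zeta^{\eps u}\le2\cdot4^t\e^{-3t}\le2^{-t}.
\]
By Fact~\ref{fact:tail}, there are $K'$ or more of them with probability at most $2^{-5t\Lambda^2K}$. The number of choices for $S$ is at most $|X|^K\le2^{\Lambda kK}\le2^{4t\Lambda^2K}$, and a union bound completes the proof.
\end{proof}

The soundness theorem now follows from Claims~\ref{cla:domain} and~\ref{cla:concepts}.

\begin{proof}[Proof of Theorem~\ref{thm:soundness}]
The conclusions of both claims hold with probability at least $1-2^{-u\Lambda}-2^{-t}\ge0.99$. In that event Fact~\ref{fact:ldim} gives $\Ldim(\cC)<K+\log K'\le2K'$. Since $u\le s\Lambda$ and $t\le s$, we have $K\le4\Lambda^2s/t$. Hence $2K'\le40\Lambda^4s/t$.
\end{proof}

\appendix

\section{The lossless expander}\label{app:guv}

We recall the argument of Guruswami, Umans and Vadhan \cite{GUV09} in our setting.

\begin{proof}[Proof of Theorem~\ref{thm:guv}]
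Let $L:=|\cL|\ge1$ and $A:=q-(D-1)h\ge(1-\theta)q$. It suffices to show that the set
\[
\mathcal N:=\{(y,G_y(f)):y\in\F_q,\ f\in\cL\}
\]
has at least $AL$ members. Suppose it has fewer. For $0\le j<L\le2^h$, let $j_0,\dots,j_{h-1}$ be the binary digits of $j$. Polynomials of the form
\[
Q(Y,Z_0,\dots,Z_{h-1})=\sum_{j<L}p_j(Y)\prod_{i<h}Z_i^{j_i},\qquad\deg p_j<A,
\]
have $AL$ coefficients, so some nonzero $Q$ of this form vanishes on $\mathcal N$. The polynomial $E$ has no root in $\F_q$. After dividing $Q$ by a power of $E$, we may therefore assume that some $p_j$ is not divisible by $E$.

For $f\in\cL$, the polynomial $Q(Y,f_0(Y),\dots,f_{h-1}(Y))$ vanishes on $\F_q$ and has degree at most $A-1+h(D-1)<q$. So it is zero. Reducing modulo $E$ gives $\sum_{j<L}p_jf^j=0$ in the field $\F_q[Y]/(E)$. A nonzero polynomial of degree less than $L$ over this field then has $L$ distinct roots, which is impossible.
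\end{proof}

\section{Truncated exhaustive search}\label{app:alg}

\begin{fact}
For every $\rho\ge1$, both dimensions have a $\rho$-approximation running in time $n^{O(1+(\log n)/\rho)}$.
\end{fact}
\begin{proof}
Let $j\ge1$. We can test whether $\VC(\cC)\ge j$ by trying all sets of $j$ elements. Also, $\Ldim(\cC)\ge j$ if and only if for some $x\in X$, the classes $\{c\in\cC:x\in c\}$ and $\{c\in\cC:x\notin c\}$ are both nonempty and have Littlestone dimension at least $j-1$. Either test takes time $(2|X|)^j\poly(n)$. Output the minimum of the dimension and $\lceil(\log n)/\rho\rceil$. This is a $\rho$-approximation, because the dimension is at most $\log n$.
\end{proof}

\section{Parameters in the proof of Theorem~\ref{thm:reduction}}\label{app:par}

The list below gives the parameters in the order in which they are chosen, together with their magnitudes. Recall that $\eta$ and $d$ are constants, that $s\le M_0\le s\polylog s$, and that $\lambda=\sqrt{\log s\log\log s}$.
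\begin{itemize}
\item $m=\lceil\sqrt{\log s/\log\log s}\,\rceil$, \ $R=\lceil128dm/\eta\rceil=\Theta(m)$, \ and $\eps=\eta/(32dR)=\Theta(1/m)$.
\item $(RM_0)^{1/m}\le q<2(RM_0)^{1/m}$. Hence $q=2^{\Theta(\lambda)}$ and $P<2^mRM_0\le s\cdot2^{O(\lambda)}$.
\item $h=\log(4P)=O(\log s)$, \ $g=\Theta(h^2/\eps)\le\polylog s$, \ $D=q/g$, \ and $\theta=h/g$.
\item $r=1+gh\log q\le\polylog s$. Hence $r^m=2^{O(m\log\log s)}=2^{O(\lambda)}$.
\item $|U|=P\cdot2^{3r^m}+2\nu$ and $|\cA|\le T\cdot2^{3qr^{m-1}}$. Hence \eqref{eq:Lambda} holds with $\Lambda=2^{O(\lambda)}$.
\item $k=\lceil3t/\eps\rceil$, \ $p=4t/T^k$, \ $\zeta=(1-1/u)^k$, \ and $N=\lceil4^t\zeta^{-u}\rceil$.
\item $K=\lceil3u\Lambda/t\rceil$ and $K'=5\Lambda^2K$. Both are at most $(s/t)\cdot2^{O(\lambda)}$.
\end{itemize}

\end{document}
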